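# A local continuum limit for the Yang–Mills Langevin dynamic in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-trivial continuum limit, locally in time, for the stochastic quantisation equation of $SU(N)$ Yang–Mills theory on the four-dimensional torus, for every sufficiently large finite $N$. The equation is scaling critical, so the BPHZ theorem for regularity structures does not apply to it. We mollify the noise in a gauge covariant way and renormalise only the coupling constant and the unit of time. The block averages of the solution are then tight at every scale, and the curvature of every limit obeys the logarithmic law predicted by asymptotic freedom, with the coefficient $11/3$. The proof is a non-perturbative, covariant renormalisation group argument. It rests on a concentration estimate whose constants do not depend on $N$.

## 1 Introduction

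Regularity structures [Hai14], together with the algebraic and analytic BPHZ theorems [BHZ19, CH16, BCCH21], give an essentially automatic local solution theory for subcritical stochastic PDEs. A central application is the Parisi–Wu equation [PW81] for a connection $A$ on $\mathbf T^d$,
$$\partial_tA=-d_A^*F_A+g\,\xi ,\tag{1.1}$$
where $\xi$ is space-time white noise. It was solved for $d=2,3$ in [CCHS22, CCHS24]; see [BCHZ26] for the long-time theory with a Higgs field in $d=2$.

In the physical dimension $d=4$ the equation is critical. Infinitely many trees have negative degree, and no finite expansion describes the solution. Perturbation theory [GW73, Pol73] predicts that a limit should nevertheless exist if, at cutoff $\varepsilon$,
$$g_\varepsilon^2\sim\frac{24\pi^2}{11N\log(1/\varepsilon)} .\tag{1.2}$$
The renormalisation of (1.1) was studied perturbatively in [BHST87, ZZ88].

Rigorous results on critical equations are of three main kinds.

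- Weak coupling limits, which are Gaussian. Examples are [CET23] and, for the four-dimensional Anderson model, [GR26, DS26]. The last paper names Yang–Mills as a future goal.
- Gaussian large-scale limits for equations with an explicit invariant measure, such as [CKM26].
- The stochastic heat flow [CSZ23], a non-Gaussian limit of a linear equation.

On the static side, Balaban proved ultraviolet stability for four-dimensional lattice gauge theory [Bal87, Bal89]; see also [MRS93]. Continuum limits are known for some other asymptotically free models [GK85, OAI26]. We know of no construction of a non-trivial limit of (1.1) in dimension four.

Theorem 2.2 provides one, along (1.2), for large $N$. It has four limitations. It is local in time, it uses prepared initial data, it gives convergence only along subsequences, and the threshold on $N$ is not explicit. It does not construct the Yang–Mills measure.

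We now describe the proof. Following Kupiainen [Kup16], and close in spirit to [Duc25], we derive an effective equation at each scale, whose force is a random analytic functional of the slow field. No expansion in trees is made. Three obstacles arise.

The first is that a non-covariant scheme generates a mass and many marginal terms. In Section 3 we place each fluctuation field in the background gauge of the slower field, an idea taken from [Abb81, Bal87] and used here in the space-time formulation of [Zwa81]. Section 5 shows that only two marginal terms then survive.

The second is the presence of large fields. Section 4 shows that the effective force at a scale with coupling $g$ is large in a given box with probability at most $e^{-c/g^2}$, where $c$ *does not depend on $N$*. By (1.2), at length $l$ this probability is $l^{c'N}$, while there are about $l^{-6}$ boxes. For large $N$, with high probability there is no large field at any scale. Large $N$ has long been used to tame large fields in spin systems [Kup80], and our use of locality and concentration is inspired by quantitative homogenisation [ABK24].

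The third is that the noise is itself renormalised: each scale contributes a non-summable fraction of the effective noise. Section 6 computes the flow of its variance and of the two marginal terms. Section 7 concludes.

## 2 Setting, definitions, and the main theorem

### 2.1 Connections and covariant kernels

Let $\mathfrak g=\mathfrak{su}(N)$ with $\langle X,Y\rangle=-2\operatorname{tr}XY$. An orthonormal basis then satisfies $\sum_b[T_b,[T_b,X]]=-NX$. We write $|X|$ for the *operator* norm.

Points of $\mathbf R^{1+4}$ are $x=(t,\vec x)$, with $|x|=|t|^{1/2}+|\vec x|$. Balls $B(x,R)$ have volume of order $R^6$, and dilations are parabolic. Repeated Latin indices are summed from $1$ to $4$.

A connection is $A=(A_0,\dots,A_4)$, with $D_\mu=\partial_\mu+[A_\mu,\cdot]$ and curvature $F_{\mu\nu}$. Gauge transformations act by $A^\gamma=\gamma A\gamma^{-1}-d\gamma\,\gamma^{-1}$. Set
$$Y_i(A)=D_jF_{ji},\qquad \mathcal E_i(A)=F_{0i}-Y_i(A).$$
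With $\psi=a_0-D_ja_j$, direct expansion gives
$$\mathcal E(A+a)=\mathcal E(A)+\mathcal L_Aa-J_A(a)-D^{A+a}\psi ,\tag{2.1}$$
where
$$(\mathcal L_Aa)_i=D_0a_i-D_jD_ja_i-2[F_{ij},a_j],\qquad J_A(a)_i=2[a_j,D_ja_i]-[a_j,D_ia_j]+[a_j,[a_j,a_i]] .$$

Let $G_A$ be the causal Green's function of $\mathcal L_A$. Fix a smooth $\chi$, supported in $B(0,\frac14)$, radial in $\vec x$, equal to $1$ near $0$, and with $\int\chi G_0=0$. Define
$$\Gamma_A(x,y)=\chi(x-y)G_A(x,y),\qquad \kappa_A=1-\mathcal L_A\Gamma_A .$$
These operators are causal and gauge covariant, and $G_A\kappa_A=(1-\chi)G_A$. The kernel $\kappa_0$ is smooth with integral one, so $\kappa_A$ is a covariant mollifier.

Fix $\sigma=20.5$. Let $|A|_x$ be the sum of the parabolic $C^\sigma$ norms of $A_1,\dots,A_4$ and the $C^{\sigma-1}$ norm of $A_0$ on $B(x,1)$, and let $\|A\|=\sup_x|A|_x$. Hölder spaces are local closures of smooth functions, and connections may be complexified.

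We use two standard facts.

**(K1)** For $\|A\|\le2$, the operators $\Gamma_A:C^{\sigma-2}\to C^\sigma$ and $\kappa_A:L^\infty\to C^\sigma$, and the function $\kappa_A(x,\cdot)\in C^\sigma$, are bounded and analytic in $A$. Their sensitivity to $A$ at distance $R$ decays faster than any exponential in $R$.

This follows from Schauder estimates and the Duhamel expansion around the scalar heat kernel. Only the bound $|[X,Y]|\le2|X||Y|$ enters, so the constants do not depend on $N$.

**(K2)** Convolve copies of $\kappa_0$ at scales $1,L^{-1},L^{-2},\dots$, at most two per scale and at least one at scale $1$. The result has support and derivatives bounded uniformly in $L\ge2$ and in the number of factors.

Indeed $|\hat\kappa_0(q)|\le\min(C,1+C|q|)$, so the product of the later Fourier transforms grows at most polynomially, while the first decays rapidly. The same holds if the time variables are dilated by factors close to one.

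### 2.2 The regularised equation and block averages

Let $\xi$ be $\mathfrak g^4$-valued white noise with covariance $2\delta$. In microscopic units the regularised equation is
$$\mathcal E(A)=g_{\rm b}\,\kappa_A^2\xi .\tag{2.2}$$
It is exactly gauge covariant, like the regularisation of [BHST87]. After rescaling space by $\varepsilon$ and time by $\varepsilon^2/\nu_\varepsilon$, and writing $g_\varepsilon=g_{\rm b}$, it reads
$$F_{0i}=\nu_\varepsilon D_jF_{ji}+g_\varepsilon\sqrt{\nu_\varepsilon}\,(\xi^A_\varepsilon)_i ,\tag{2.3}$$
where $\xi_\varepsilon^A$ is the covariantly mollified noise.

An adapted $A_0$ can be removed by an adapted gauge transformation, which maps $\xi$ to another white noise. Thus (2.3) is (1.1), mollified and run at speed $\nu_\varepsilon$.

As in lattice gauge theory, we describe the limit through block averages. For constants $\alpha,\beta$ write $\ell(A)=\alpha Y(A)+\beta F_{0\cdot}(A)$ and $|\ell|=|\alpha|+|\beta|$.

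**Definition 2.1.** A connection $A$ is a *block average* of $B$ at scale one if $a=B-A$ is small and, for some small $\ell$,
$$a_0=D_ja_j,\qquad a=\Gamma_A(1+\kappa_A)\big(\mathcal E(B)+J_A(a)-\ell(A)\big).\tag{2.4}$$
Other scales are obtained by rescaling space and time.

This relation is covariant and causal, and it does not involve the noise. For abelian fields and $\ell=0$ it says that $A=\kappa_0*\kappa_0*B$ up to gauge. When $\mathcal E(B)$ is small, (2.4) is a contraction for $a$. It therefore determines $A$ from $B$ and from the initial history of $A$.

### 2.3 Main result

Let $\mathbf T^4=(\mathbf R/20\mathbf Z)^4$; by scaling, the side length plays no role.

**Theorem 2.2.** *There are absolute constants $L,N_0,c,c_0>0$ with the following property. Let $N\ge N_0$ and let $g_*>0$ be small enough, depending on $N$. Then there are a sequence $\varepsilon=L^{-n}\to0$, constants*
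$$g_\varepsilon^2=\frac{24\pi^2+o(1)}{11N\log(1/\varepsilon)},\qquad \nu_\varepsilon=\big(\log(1/\varepsilon)\big)^{13/22+o(1)},$$
*adapted random connections $A^{(0)}_\varepsilon,\dots,A^{(n)}_\varepsilon$ on $\mathbf R\times\mathbf T^4$, and events $\Omega_\varepsilon$ of probability at least $1-e^{-c/g_*^2}$, such that the following hold.*

1. *On $\Omega_\varepsilon$ and for $t\in[0,1]$, the connection $A_\varepsilon^{(n)}$ solves (2.3). Each $A_\varepsilon^{(k)}$ with $k<n$ is a block average of $A_\varepsilon^{(k+1)}$ at length scale $L^{-k}$, with deterministic $\ell$ and time unit.*
2. *For each $k$, the connections $A_\varepsilon^{(k)}$ are bounded in $C^{19}$ uniformly in $\varepsilon$. Hence they converge jointly in law in $C^{18}_{\rm loc}$ along a subsequence.*
3. *Let $(A^{(k)})_{k\ge0}$ be any such limit, and let $\mathcal F_k$ be the average of $\langle F_{ij},F_{ij}\rangle(A^{(k)})$ over $[0,1]\times\mathbf T^4$. Then, with $l=L^{-k}$,*
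$$l^4\log(1/l)\,\mathcal F_k\longrightarrow c_0\,(N^2-1)\,\frac{24\pi^2}{11N}\qquad\text{in }L^1\text{ as }k\to\infty .\tag{2.5}$$

The constant $c_0$ is given in (7.1). The quantity $l^4\mathcal F_k$ is gauge invariant and is an analogue of the gradient flow coupling of [Lüs10]. It would vanish for a flat limit and tend to a positive constant for a free field. Since (2.5) holds in probability, it holds in particular on the event where the equation is satisfied.

**Constants.** $C$ and $c$ are absolute, $C_L$ depends on $L$, and $C_N$ depends on $N$, $L$ and $\delta$. We choose, in this order, $K$ (Section 4), $L$, a threshold $\delta$, $N$, and $g_*$.

## 3 A covariant renormalisation map

### 3.1 Local functionals

For a field $u$ with local norms $|u|_y$, set $[u]_{x,\mu}=\sup_ye^{-\mu|x-y|}|u|_y$. A bounded analytic map $\Phi$ from a ball of fields to fields is *local at rate $\mu$* if
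$$|D\Phi[u]\dot u|_x\le C[\dot u]_{x,\mu}.$$
Compositions preserve this property. By Neumann series, so do fixed points of maps for which the constant in the unknown is less than one.

On a smaller ball, a local map satisfies
$$|D^q\Phi[u](\dot u_1,\dots,\dot u_q)|_x\le C_q\prod_i[\dot u_i]_{x,\mu/(q+1)} .\tag{3.1}$$
To see this, split each $\dot u_i$ by a partition of unity. In each term use locality in the argument farthest from $x$ and Cauchy's estimate in the others. The resulting series converges. In particular, derivatives can be evaluated on polynomials.

A *functional* $\phi$ is a map, local at rate $1$, from $\{\|A\|<1\}$ to bounded $\mathfrak g_{\mathbf C}^4$-valued functions. Its size at $x$ is
$$\|\phi\|_x=\sup_{\|A\|<1}\Big(|\phi[A](x)|+\sup_{[\dot A]_{x,1}\le1}|D\phi[A]\dot A(x)|\Big),\qquad\|\phi\|=\sup_x\|\phi\|_x .$$

Give $A_j$ and $\partial_j$ dimension $1$, and $A_0$ and $\partial_t$ dimension $2$. For a functional $f$, expand in $A$ at $0$ and replace each argument by its Taylor series at $x$. Keeping the monomials $\tau$ of dimension $d_\tau\le3$ defines
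$$\operatorname{Loc}f[A](x)=\sum_\tau c_\tau(x)\,\tau[A](x).$$
The tensors $c_\tau(x)$ have order at most four and multilinear norm at most $C\|f\|_x$. The coefficient of dimension zero is $f[0]$.

Let $A^L_j=L^{-1}A_j(\cdot/L)$ and $A_0^L=L^{-2}A_0(\cdot/L)$, and define
$$\mathcal Sf[A](x)=L^3f[A^L](Lx),\qquad \mathcal Tf[A]=\kappa_A\,\mathcal Sf[A].$$

**Lemma 3.1.** *For large $L$, the value of $\mathcal Tf$ at any point of $B(x,1)$ has the form*
$$L^{-1}\operatorname{avg}_y\,T_yf(y)+\sum_\tau L^{3-d_\tau}\sum_{z\in\mathbf Z^5}T_{\tau,z}\big(\operatorname{avg}_y\,e_z(y)c_\tau(y)\big).\tag{3.2}$$
*The averages are over a box of radius $CL$ around $Lx$, and $|e_z|=1$. The deterministic linear maps have norms $\|T_y\|\le C$ and $\|T_{\tau,z}\|\le C(1+|z|)^{-6}$, with $|z|$ Euclidean. The first term of (3.2) is $\mathcal T(f-\operatorname{Loc}f)$. The bounds also hold for functionals on the ball of radius $2$ at rate $2$.*

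*Proof.* Since $\|A^L\|\le C/L$, Cauchy's estimate bounds the terms of degree at least four in $f[A^L]$ by $CL^{-4}\|f\|_y$. In the terms of lower degree, Taylor's formula and (3.1) bound everything of dimension at least four by the same quantity. The same argument applies to the derivative in $A$. This gives the first term.

In the remaining terms, $c_\tau$ is integrated against $y\mapsto\kappa_A(x,y)\otimes\tau[A](y)$. This function is compactly supported and has six bounded Euclidean derivatives in the projective tensor norm. Expanding it in a Fourier series gives the second term. ∎

### 3.2 One step

Let $\|\phi\|\le\delta$, $f[A]=\kappa_A\phi[A]$ and $|\ell|\le\delta$. Given $A$ with $\|A\|<2$, solve
$$a_0=D_ja_j,\qquad a=\Gamma_A(1+\kappa_A)W,\qquad W=\mathcal Sf[A+a]+J_A(a)-\ell(A),\tag{3.3}$$
and set $\phi'[A]=\kappa_AW$. Since $\mathcal L_Aa=(1-\kappa_A^2)W$, identity (2.1) gives
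$$\mathcal E(A+a)-\mathcal Sf[A+a]=(\mathcal E-\ell)(A)-\kappa_A\phi'[A].\tag{3.4}$$
Thus a solution of the coarse equation yields a solution of the fine one.

Write $[\phi]_x=\int e^{-3|x-y|}\|\phi\|_{Ly}\,dy$.

**Lemma 3.2.** *For $L$ large and $\delta\le\delta(L)$, equation (3.3) has a unique small solution. It is causal, gauge covariant and analytic in $(A,\phi,\alpha,\beta)$, and $|a|_x\le C_L([\phi]_x+|\ell|)$. Moreover $\phi'=\mathcal Tf-\kappa_A\ell(A)+Q(\phi)$, with*
$$\|Q(\phi)\|_x\le C_L([\phi]_x+|\ell|)^2,$$
$$\|Q(\phi)-Q(\bar\phi)\|_x\le C_L([\phi]_x+[\bar\phi]_x+|\ell|)\,[\phi-\bar\phi]_x .$$

*Proof.* The field $W$ lies in $C^{\sigma-2}$, so $a_j\in C^\sigma$ and $a_0\in C^{\sigma-1}$: no derivative is lost. The connection $(A+a)^L$ has norm at most $C/L+C_L\|a\|<\frac12$, so $\mathcal Sf[A+a]$ is defined.

Regard $\phi$ as a field with local norms $\int_{B(y,1)}\|\phi\|_{Ly'}\,dy'$. This is allowed because $\phi$ enters only through $\kappa$. Rate $1$ in the old units exceeds rate $100$ in the new ones. By (K1), the right side of (3.3) is therefore local at rate $100$ in all variables. Its constant in $a$ is at most $C_L(\delta+\|a\|)$, so the fixed point exists and is local. Covariance and causality follow from uniqueness.

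Finally,
$$Q=\kappa_A\big(\mathcal Sf[A+a]-\mathcal Sf[A]+J_A(a)\big)$$
vanishes to second order in $(\phi,\alpha,\beta)$. The bounds follow from Taylor's formula and (3.1). ∎

To finish the step we restore the form of the equation. One has $\mathcal E-\ell=(1-\beta)F_{0\cdot}-(1+\alpha)Y$. We multiply the unit of time by
$$\theta=\frac{1-\beta}{1+\alpha}$$
and divide the equation by $1+\alpha$, which turns $\mathcal E-\ell$ into $\mathcal E$. The outer operator $\kappa_A$ in (3.4) is then written in a slightly dilated time variable. We keep the same symbol for it, since only (K1), (K2) and its Lipschitz dependence on $\theta$ are used.

### 3.3 The flow

Until Section 7 the noise is on all of $\mathbf R^{1+4}$. Start from $\phi_0=g_{\rm b}\kappa_A\xi$. Given $\phi_n$, put
$$\hat\phi_n(x)=\min\big(1,\delta/\|\phi_n\|_x\big)\,\phi_n(x),\qquad f_n=\kappa_A\hat\phi_n,\qquad\zeta_n=f_n[0].$$
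The truncation is $2$-Lipschitz, causal and independent of $A$.

All these objects are stationary. Their laws are invariant under constant gauge transformations and under the symmetries of the cube. Hence $\mathbf E\zeta_n=0$, and we may define the *running coupling* $g_n$ by
$$\int\mathbf E\,\zeta_n(0)\otimes\zeta_n(x)\,dx=2g_n^2\,\mathrm{Id}.$$

Consider the two test connections whose only non-zero component is
$$A_1=\tfrac12x_2^2\,T\qquad\text{or}\qquad A_1=t\,T,\qquad T\in\mathfrak g .\tag{3.5}$$
By symmetry, the linear response of $\mathbf Ef_n$ to them at $x=0$ has first component $\alpha_nT$ and $\beta_nT$ respectively. This defines $\ell_n$, and $|\ell_n|\le C\|\mathbf Ef_n\|$.

Applying the step to $(\hat\phi_n,\ell_n)$ defines $\phi_{n+1}$, together with $Q_n$ and $\theta_n$. Objects of level $n$, including balls, are always written in the coordinates of that level.

**Lemma 3.3.** *If two noise configurations agree on $B(x,R)$, the corresponding $\hat\phi_n$ differ at $x$ by at most $C\delta e^{-R}$. If $R\ge3$, the $\phi_n$ differ by at most $\delta e^{-R}$.*

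*Proof.* For $R<3$ the first claim is the bound $\|\hat\phi_n\|\le\delta$. For $R\ge3$ we use induction; the case $n=0$ is trivial. The terms $\mathcal Tf_n$ differ by at most $CL^3\delta e^{-L(R-2)/2}$, and the terms $Q_n$ by at most $C_L\delta^2e^{-R}$. For $L$ large and $\delta$ small the sum is at most $\delta e^{-R}$. ∎

## 4 Estimates on large fields

For a random field or functional $U$, write $\Delta_RU(x)=U(\xi)(x)-U(\xi')(x)$. Here $\xi'$ is obtained by resampling $\xi$ outside a set containing $B(x,R)$, and bounds are required for all such sets. For $R=0$ the set may be empty, so $\Delta_0$ controls $U-\mathbf EU$.

We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, with $p$ an even integer. Given $g>0$, let $p_0=2N^2$ and let $p_*$ be the largest even integer below $(\delta/100Kg)^2$.

We say that $\phi$ satisfies $\mathrm H(K)$ if, for all $x$ and $R\ge0$,
$$\big\|\,\|\Delta_R\phi\|_x\big\|_p\le Kg\sqrt p\,e^{-R}\qquad(p_0\le p\le p_*),$$
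$$\|\Lambda(\Delta_R\phi)\|_p\le Kg\sqrt p\,e^{-R}\qquad(2\le p\le p_*).$$
The second bound is required for every linear form with $|\Lambda(\cdot)|\le\|\cdot\|_x$.

**Proposition 4.1.** *There are absolute $K,L,\delta$ such that the following holds for every $N$ and all $g\le g(N)$. Suppose that $g_{\rm b}\le g$ and that $g_i+\|\mathbf E\phi_i\|+|\ell_i|\le g$ for all $i\le n$. Then $\phi_0,\dots,\phi_{n+1}$ satisfy $\mathrm H(K)$, and for $i\le n+1$*
$$\mathbf P\Big(\sup_{y\in B(x,1)}\|\phi_i-\mathbf E\phi_i\|_y>\delta/4\Big)\le e^{-p_*}.\tag{4.1}$$

*Proof.* The dimension enters through one observation. The norm of a tensor of order at most four, over spaces of dimension at most $CN^2$, is at most twice the maximum of $e^{CN^2}$ linear forms. For $p\ge p_0$, an $L^p$ bound on linear forms therefore gives the same bound on the norm, up to an absolute factor.

Combined with the Fourier expansion used in Lemma 3.1, this gives the claim for the Gaussian functional $\phi_0$. Assume the claim up to level $n$.

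*Step 1: truncation and nonlinear terms.* Let $i\le n$, $2\le s\le p_*$ and $\bar s=s\vee p_0$. We claim that
$$\big\|\,\|\Delta_R(\hat\phi_i-\phi_i)\|_x\big\|_s\le C\delta^{-1}K^2g^2\bar s\,e^{-R},\qquad\big\|\,\|\Delta_RQ_i\|_x\big\|_s\le C_LK^2g^2\bar s\,e^{-R}.\tag{4.2}$$

The first quantity is at most $3\|\Delta_R\phi_i\|_x$. It vanishes unless the truncation acts for $\xi$ or for $\xi'$, which has probability at most $2e^{-p_*}$. If $2\bar s\le p_*$, use Hölder's inequality and $e^{-p_*/2\bar s}\le(2\bar s/p_*)^{1/2}$. Otherwise use $\mathrm H(K)$ directly.

It follows that $\hat\phi_i$ and $f_i$ satisfy $\mathrm H(CK)$. By Lemma 3.3, the first bound in $\mathrm H(CK)$ then holds for them for all $p\ge p_0$. The estimate for $Q_i$ now follows from Lemma 3.2 and Hölder's inequality.

Since $K^2g^2s\le\delta Kg\sqrt s$, the term $Q_n$ satisfies $\mathrm H(C_L\delta K)$ for small $g$.

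*Step 2: $R\ge3$.* By Minkowski's inequality, $\Delta_R\mathcal Tf_n$ obeys both required bounds with $K$ replaced by $CL^3e^{-L(R-2)/2+R}K$. This is at most $CK/L$ for large $L$.

For $R<3$ it suffices to bound $\mathcal T(f_n-\mathbf Ef_n)$, which we do term by term in (3.2).

*Step 3: terms of positive dimension.* The first term of (3.2) contributes $CL^{-1}Kg\sqrt p$. For $d_\tau\ge1$, apply Lemma A.1 with $b=0$ to linear forms of $c_\tau$. The average gains $L^{-3}$, so these terms contribute $CL^{-d_\tau}Kg\sqrt p$.

*Step 4: the noise.* It remains to bound $\int\Psi_n\Lambda(\zeta_n)$, where $|\Psi_n|\le CL^{-3}$ is supported in a ball of radius $CL$ and $|\Lambda(X)|\le|X|$.

Up to the normalising factors, which are $1+O(g)$,
$$\zeta_i=\kappa_0*\kappa_0*\mathcal S\zeta_{i-1}+\eta_i,\qquad\eta_i=\kappa_0*\big(Q_{i-1}[0]+(\hat\phi_i-\phi_i)[0]\big).$$
Put $r_i=L^{n+1-i}$, and let $j<n$ be the largest index with $r_j\ge g^{-100}$. Iterating,
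$$\int\Psi_n\Lambda(\zeta_n)=\int\Psi_j\Lambda(\zeta_j)+\sum_{j<i\le n}\int\Psi_i\Lambda(\eta_i).$$
By (K2), $|\Psi_i|\le Cr_i^{-3}$, its support has radius $Cr_i$, and $\Psi_j$ is smooth at scale $r_j/L$. If $j<0$, we stop at level $0$ and the first term is replaced by a Gaussian of variance at most $Cg^2$.

The sum has $O(\log g^{-1})$ terms. By (4.2), Lemma A.1 applies to each with $b=(C_L+C\delta^{-1})K^2g^2$ and $a=bp_0$. For $p\le p_*$ the sum is thus bounded in $L^p$ by
$$C_Ng^2\log(g^{-1})\sqrt p+CL^{-3}bp\ \le\ \big(o(1)+CL^{-3}+C_L\delta\big)Kg\sqrt p .$$
Here $o(1)$ refers to $g\to0$ at fixed $N$.

For the first term put $h=g^{-10}$, and replace $\zeta_j(y)$ by its conditional expectation given the noise in $B(y,h)$. By Lemma 3.3 the error is negligible. Cut the support of $\Psi_j$ into boxes of radius $h$. These fall into $C$ classes, within each of which the box integrals are independent.

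Each box integral is at most $Cr_j^{-3}h^6$. On a box, $\Psi_j$ is almost constant, and the covariance of $\zeta_j$ decays exponentially and has integral $2g_j^2\,\mathrm{Id}$. Also $|X|^2\le\langle X,X\rangle$. So each box integral has variance at most $Cr_j^{-6}h^6(g^2+h^{-1})$. Bernstein's inequality bounds the first term by
$$Cg\sqrt p+Cp\,r_j^{-3}h^6\le C_0g\sqrt p ,$$
where $C_0$ is absolute. In particular $C_0$ does not involve $K$.

*Conclusion.* The functional $\phi_{n+1}$ satisfies $\mathrm H(K')$ with
$$K'=CC_0+\big(CL^{-1}+C_L\delta+o(1)\big)K .$$
Choose $K$, then $L$, then $\delta$, then $g$, so that $K'\le K$. All the bounds on $\phi_{n+1}-\mathbf E\phi_{n+1}$ hold with a supremum over $B(x,1)$. Markov's inequality with $p=p_*$ gives (4.1). ∎

From now on $K,L,\delta$ are fixed, so $p_*\ge c/g^2$ with $c$ absolute.

## 5 The Ward identity

We first state the induction hypothesis that drives the rest of the proof. Let
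$$b_N=\frac{11N}{24\pi^2}\log L .$$
Writing $\mathbf E^c$ for the joint cumulant, set
$$\mathfrak c_q(n)=\int\sup\big|\mathbf E^c\big[\Lambda_1\hat\phi_n[A_1](0),\Lambda_2\hat\phi_n[A_2](x_2),\dots,\Lambda_q\hat\phi_n[A_q](x_q)\big]\big|\,dx_2\cdots dx_q .$$
The supremum is over $\|A_i\|<1$ and linear forms $\Lambda_i$ of norm one.

Hypothesis $(\mathrm I_n)$ states that for all $i\le j\le n$ and $q\in\{3,4\}$,
$$g_j\le2g_*,\qquad\|\mathbf E\phi_j\|\le C_1g_j^2,\qquad\mathfrak c_q(j)\le C_1g_j^{q+1},$$
$$g_j^{-2}\le g_i^{-2}-\tfrac12b_N(j-i)+C_2 .\tag{5.1}$$
The constants $C_1$ and then $C_2$ will be chosen depending on $N$, before $g_*$.

Under $(\mathrm I_n)$ we have $g_i\le2g_j$ for $i\le j$. Proposition 4.1 thus applies at each level $j\le n$ with $g=3g_j$, and the truncation acts there with probability at most $e^{-c/g_j^2}$.

The truncation is the only operation that breaks gauge covariance. To measure its effect, let
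$$w_j=\sup_{\gamma,x}\mathbf E\sup_{\|A\|\le1/2}\big|\hat\phi_j[A^\gamma;\mathrm{Ad}_\gamma\xi]-\mathrm{Ad}_\gamma\hat\phi_j[A;\xi]\big|(x).$$
Here $\gamma$ ranges over deterministic $SU(N)$-valued maps in a small fixed $C^{\sigma+1}$ neighbourhood of $1$. Note that $\mathrm{Ad}_\gamma\xi$ is again a white noise.

**Lemma 5.1.** *If $N\ge N_0$ and $(\mathrm I_n)$ holds, then $w_j\le C_Ne^{-c/g_j^2}$ for all $j\le n$.*

*Proof.* The functional $\phi_0$ is exactly covariant. The step is covariant, evaluates the old functional only on the ball of radius $\frac12$, and is Lipschitz in it. Therefore
$$w_{i+1}\le C_Lw_i+2\,\mathbf E\|\hat\phi_{i+1}-\phi_{i+1}\|_0 ,$$
and so $w_j\le C_N\sum_{i\le j}C_L^{j-i}e^{-c/g_i^2}$. By (5.1) this series is geometric once $c\,b_N/2>1+\log C_L$. ∎

**Lemma 5.2.** *Let $h$ be a deterministic functional of norm at most one. Assume that it is invariant under translations, equivariant under the symmetries of the cube and constant gauge transformations, and gauge covariant up to an error $w$ in the above sense. Then*
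$$\operatorname{Loc}h=\alpha Y+\beta F_{0\cdot}+O(C_Nw^{1/4}),$$
*where $\alpha,\beta$ are its responses to (3.5). If $h$ is instead a $\mathfrak g$-valued scalar, its terms of dimension at most two are $O(C_Nw^{1/4})$.*

*Proof.* Write $\operatorname{Loc}h=\sum_dh_d$ by dimension. Apply the covariance to a fixed pair $(A,\gamma)$ with $\gamma(0)=1$, dilated by a factor $r$. At $x=0$,
$$\Big|\sum_{d\le3}r^{-d}\big(h_d[A^\gamma]-h_d[A]\big)\Big|\le w+Cr^{-4}.$$
Taking three values of $r$ of order $w^{-1/4}$ shows that each $h_d$ is covariant up to $Cw^{1/4}$. This is a linear condition on a finite-dimensional space, so it suffices to treat $w=0$.

Pass to the radial gauge at $0$. Then $A(0)=0$, and all nonlinear monomials of dimension at most three vanish. The remaining derivatives of $A$ are linear in $F_{jk}$, $D_iF_{jk}$ and $F_{0j}$. Schur's lemma makes the coefficients scalar. Cubic symmetry leaves only $D_jF_{ji}$ and $F_{0i}$ in the vector case, and nothing in the scalar case. ∎

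For a stationary field or functional we write $U=O(g^q)$ if, for every $p$, the $L^p$ norms of $U$ and of $e^{cR}\Delta_RU$ are at most $C_{N,p}\,g^q$. A subscript $m$ allows the constants to depend on $m$. With $g=g_n$, Section 4 gives $\hat\phi_n=O(g)$, $Q_n=O(g^2)$, and $\hat\phi_n-\phi_n=O(g^q)$ for every $q$.

The joint cumulant of such variables is bounded by the product of their sizes times $e^{-c\,\mathrm{diam}}$. To see this, split the points into two distant groups and condition each variable on the noise near it.

**Lemma 5.3.** *If $C_1$ is large and $(\mathrm I_n)$ holds, then*
$$\|\mathbf E\phi_{n+1}\|\le\tfrac1{32}C_1g_n^2,\qquad\mathfrak c_q(n+1)\le\tfrac1{32}C_1g_n^{q+1},\qquad w_{n+1}\le C_Ne^{-c/g_n^2}.$$

*Proof.* By Lemmas 5.1 and 5.2, $\operatorname{Loc}\mathbf Ef_n-\ell_n$ is negligible. Lemmas 3.1 and 3.2 then give
$$\|\mathbf E\phi_{n+1}\|\le CL^{-1}\|\mathbf E\phi_n\|+C_Ng_n^2 .$$
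Proposition 4.1 now bounds the truncation at level $n+1$, and hence $w_{n+1}$.

Up to a deterministic term and $O(g_n^2)$, the variable $\hat\phi_{n+1}[A](x)$ is an integral of $\hat\phi_n[A^L]$ against a kernel of size $CL^{-3}$ supported in a ball of radius $CL$. Hence
$$\mathfrak c_q(n+1)\le CL^{6-3q}\mathfrak c_q(n)+C_Ng_n^{q+1}.$$
We may assume that $L$ was chosen large enough for both recursions to contract. ∎

## 6 The running coupling

**Proposition 6.1.** *Let $m\ge1$, assume $(\mathrm I_{n+m-1})$, and let $g=g_n$ be small depending on $m$ and $N$. Then*
$$g_{n+m}^{-2}=g^{-2}-b_Nm+O(1)+O_m(g),$$
$$\sum_{i=n}^{n+m-1}\log\theta_i=g^2\Big(\tfrac{13}{22}b_Nm+O(1)+O_m(g)\Big).$$
*The terms $O(1)$ depend on $N$ and $C_1$, but not on $m$ or $C_2$.*

*Proof.* The case $m=1$ shows that the couplings in the window are comparable to $g$, so we may assume this.

We use the coordinates of level $n$, and put $r_i=L^i$, $r=L^m$ and
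$$\lambda=\frac{Ng^2\log r}{8\pi^2}.$$
Write $f=f_n$, $\tilde f=f-\mathbf Ef$ and $\tilde\phi=\hat\phi_n-\mathbf E\hat\phi_n$. Let $\kappa_i$ and $\chi_i$ denote $\kappa$ and $\chi$ at scale $r_i$, and let $P_i=\kappa_i^2\cdots\kappa_1^2$.

*Step 1: an identity across the window.* Given a background $A$ at level $n+m$, let $a=a^{[1]}+\dots+a^{[m]}$ be the sum of the solutions of (3.3) in the $m$ steps. The background for $a^{[i]}$ is $A+\sum_{j>i}a^{[j]}$.

Iterating (3.4) and using (2.1), we get, up to negligible truncation errors,
$$\ell^\sharp(A)+f^\sharp[A]=f[A+a]-\mathcal L_Aa+J_A(a)+D^{A+a}\psi .\tag{6.1}$$
Here $f^\sharp$ is $f_{n+m}$ with all rescalings undone, and $\ell^\sharp=\sum_{i=n}^{n+m-1}\ell_i+O_m(g^4)$. Up to $O_m(g^3)$, the gauge defect $\psi$ is a sum of brackets $[a^{[j]}_k,a^{[i]}_k]$.

By Lemma 3.2, every term of (6.1) has a Taylor expansion in $\hat\phi_n$, with remainder $O_m(g^4)$ after third order. To first order $a=X+O_m(g^2)$, where
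$$X_0=D_jX_j,\qquad X=H_A\tilde\phi[A],\qquad H_A=G_A(1-P_m)\kappa_A .$$
The kernel $H_A$ is supported in $|x-y|\le Cr$. We write $J^{(2)}$ for the quadratic part of $J$.

*Step 2: the drift.* Take the expectation of (6.1), and then the linear response at $x=0$ to a connection from (3.5). Denote this response by a dot.

The functionals $\mathbf Ea$ and $\mathbf E\psi$ are covariant up to a negligible error, by Lemmas 5.1 and 5.3. By Lemma 5.2, the terms $\mathcal L_A\mathbf Ea$ and $D\,\mathbf E\psi$ do not contribute. The responses of $\mathbf Ef$ and $\mathbf Ef^\sharp$ are $O(g^2)$. Up to $O_m(g^3)$, two terms remain: $\mathbf E\,D\tilde f[A]X$ and $\mathbf EJ^{(2)}_A(X)$.

We have
$$H_A=(1-\chi)G_A-(1-\chi_m)G_A\,\kappa_mP_{m-1}\kappa_A .$$
The kernels $G_0$ and $\dot G$ are homogeneous, of degrees $-4$ and $-1$. Within distance $Cr$ of the origin, the second term is smooth at scale $r$, is $O(r^{-4})$, and has response $O(r^{-1})$. This follows from (K2) and the bound $Cr_ir^2$ on the $L^1$ norm of $\dot\kappa_i$.

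The covariance of $\tilde\phi[0]$ is $O(g^2)$, decays exponentially, and has integral $2g^2$. The response of the covariance at $(y,y')$ is $O(g^2(1+|y|)^2e^{-c|y-y'|})$.

The first remaining term only involves $H$ and $\dot H$ near the origin, up to exponential tails. So its response is $O(g^2)$.

In the second term, the response of the covariance gives an integrand of degree $-7$, and so does the error made by replacing the covariance by $2g^2\delta$. Both are integrable at infinity. The part of $H$ at scale $r$ contributes $O(g^2)$. What is left is homogeneous of degree $-6$. Up to $O(g^2)$, we may therefore compute with the equal-time covariance
$$2g^2\int_1^{r^2}U_sU_s^*\,ds ,$$
where $U_s$ is the propagator of $\mathcal L_A$ from time $-s$ to $0$.

For static $A$, this equals $g^2\int_2^{2r^2}e^{-s\mathcal H}ds$ with $\mathcal H=-D_jD_j-2\operatorname{ad}F$. The kernel of $e^{-s\mathcal H}$ is
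$$(4\pi s)^{-2}e^{-|\vec x-\vec y|^2/4s}(h_0+sh_1+\cdots).$$
In the radial gauge at $\vec y=0$ one has $h_0=1$ and $(1+x_kD_k)h_1=-\mathcal Hh_0$. Also $D_jD_j1=-\frac13x_k\operatorname{ad}Y_k$ to linear order. So, on the diagonal,
$$(D_kh_1)_{ij}=\operatorname{ad}\big(D_kF_{ij}-\tfrac16\delta_{ij}Y_k\big).$$

For $A_k=te_k$, the symbol of $U_sU_s^*$ to linear order is $e^{-2sp^2}(1-2is^2p_k\operatorname{ad}e_k)$. Multiplying by $2g^2ip_k$ and integrating in $p$ and $s$ gives $\frac14(\lambda/N)\operatorname{ad}e_k$.

Since $\sum_b[T_b,[Z,T_b]]=NZ$, the response of $\mathbf E[X_j,D_kX_i]$ is
$$\lambda\big(D_kF_{ij}-\tfrac16\delta_{ij}Y_k+\tfrac14\delta_{ij}F_{0k}\big)+O(g^2).$$
Inserting this in $J^{(2)}$ gives $-\frac53\lambda Y_i-\frac12\lambda F_{0i}$. Up to $O(g^2)+O_m(g^3)$, we conclude that
$$\sum\alpha_i=-\tfrac53\lambda,\qquad\sum\beta_i=-\tfrac12\lambda .\tag{6.2}$$

*Step 3: the noise.* For stationary fields write $(U,V)=\int\operatorname{Cov}(U(0),V(x))\,dx$, evaluated on a fixed unit component. Total derivatives do not contribute to this form.

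Set $A=0$ in (6.1). Modulo total derivatives,
$$f^\sharp[0]=\zeta_n+\Phi_2+\Phi_3+D(\mathbf Ef)[0]X+O_m(g^4),$$
where $\Phi_2=D\tilde f[0]X+J^{(2)}_0(X)$ and $\Phi_3$ is cubic in $\tilde f$. The term $D(\mathbf Ef)[0]X$ does not contribute either, because $\int H_0=0$. Hence
$$(f^\sharp[0],f^\sharp[0])=2g^2+2(\zeta_n,\Phi_2)+2(\zeta_n,\Phi_3)+(\Phi_2,\Phi_2)+O_m(g^5).$$

The term $(\zeta_n,\Phi_2)$ is a third cumulant. It is integrated against the bounded kernel $H_0$, or against
$$\int|H_0(y)|\,|\nabla H_0(y+w)|\,dy\le C .$$
So it is at most $C_N\mathfrak c_3(n)=O(g^4)$.

In the other two terms, fourth cumulants contribute $O_m(g^5)$, so Wick's formula applies. We work in Fourier space, with $q=(q_0,\vec q)$ measured parabolically. There
$$\hat H=\frac{(1-\hat P_m)\hat\kappa_0}{iq_0+|\vec q|^2}.$$
It decays rapidly for $|q|\ge1$ and is bounded by $C\min(|q|^{-2},r^2)$. The spectral density of $\tilde\phi[0]$ is $2g^2(1+O(|q|))$. Spectral densities involving $D\tilde f$ are $O(g^2)$ times a polynomial in $q$.

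In $(\Phi_2,\Phi_2)$, the pairings involving $D\tilde f$ have integrands $O(g^4|q|^{-5})$ near zero. They contribute $O(g^4)$.

At zero total frequency, the symmetrised vertex of $J^{(2)}_i$ is $q_j\delta_{ik}+q_k\delta_{ij}-q_i\delta_{jk}$. Its square, summed over $j,k$ and averaged over directions, is $\frac52|\vec q|^2$. Therefore, up to $O(g^4)$,
$$(\Phi_2,\Phi_2)=2N\int_{1/r\le|\vec q|\le1}\frac{(2g^2)^2\,\frac52|\vec q|^2}{(q_0^2+|\vec q|^4)^2}\,\frac{dq}{(2\pi)^5}=5\lambda g^2 .$$

It remains to show that $(\zeta_n,\Phi_3)=O(g^4)+O_m(g^5)$. Let
$$u[A](y)=\int\operatorname{Cov}\big(\zeta_n(x),f[A](y)\big)\,dx ,$$
with $\zeta_n$ evaluated on the fixed component. This is a translation-invariant functional of size $O(g^2)$. By Wick's formula, $(\zeta_n,\Phi_3)$ is the mean of the term that is linear in $u$ and quadratic in $\tilde f$ when $\tilde f$ is replaced by $\tilde f+u$.

Since $u[0]$ is constant and $\int\Gamma_0=0$, no $a^{[i]}$ contains a term linear in $u$ and free of noise. Also $\mathbf Ea=0$ by symmetry. The mean in question is therefore
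$$\mathbf E\Big[D\tilde f[0]Z+2J^{(2)}_0(X,Z)+\tfrac12D^2u[0](X,X)\Big],\tag{6.3}$$
where $Z$ is the part of $a$ that is bilinear in $(u,\tilde f)$.

The bilinear part of $\psi$ vanishes. So (6.1) gives
$$\mathcal L_0Z=Du[0]X-S*\tilde\phi[0],$$
where the last term is the bilinear part of $f^\sharp[0]$.

To bound $S$, follow it through the steps. By (3.3),
$$\hat S_i=\hat\kappa_i^2\,(\hat S_{i-1}+\hat V_i),$$
where $V_i$ is the derivative of $A\mapsto P_{i-1}u[A]$ at $0$, applied to the first-order fluctuation of step $i$. That derivative has size $g^2r_i$ and the fluctuation has multiplier of size $r_i^2$. Hence $|\hat V_i|\le C_Ng^2r_i^3(1+r_i|q|)^C$, and summing over $i$ with (K2),
$$|\hat S|\le C_Ng^2r^3(1+r|q|)^{-10}.$$

The multiplier of $Z$ thus decays rapidly for $|q|\ge1$ and is bounded by
$$C_Ng^2\big(|q|^{-4}+r^3|q|^{-2}(1+r|q|)^{-10}\big).$$
The most singular integrand in (6.3) is this times $g^2|q||\hat H|$. Its integral is $O(g^4)$ uniformly in $r$, as required. We have shown that
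$$(f^\sharp[0],f^\sharp[0])=2g^2\Big(1+\tfrac52\lambda+O(g^2)+O_m(g^3)\Big).\tag{6.4}$$

*Step 4: normalisation.* The form $(\cdot,\cdot)$ is invariant under $\mathcal S$. Normalising one step divides it by $\theta(1+\alpha)^2=(1-\beta)(1+\alpha)$. By (6.2) and (6.4), with the same errors,
$$\frac{g_{n+m}^2}{g^2}=1+\Big(\tfrac52-\tfrac12+\tfrac53\Big)\lambda=1+\tfrac{11}3\lambda,\qquad\sum\log\theta_i=\Big(\tfrac12+\tfrac53\Big)\lambda=\tfrac{13}6\lambda .$$
This is the claim. ∎

**Corollary 6.2.** *Let $N\ge N_0$, let $g_*$ be small, and let $g_{\rm b}<g_*/2$. There is a first $n$ with $g_n\ge g_*$, and $(\mathrm I_n)$ holds. Moreover $g_{n-k}^{-2}=(b_N+o(1))k$ as $k\to\infty$, uniformly in $n\ge k$, and $\sum_{i<n}\log\theta_i=(\frac{13}{22}+o(1))\log n$.*

*Proof.* Since $\phi_0$ is Gaussian and its truncation is negligible, $g_0/g_{\rm b}$ is close to one and $(\mathrm I_0)$ holds. Fix $C_1$ as in Lemma 5.3.

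Choose $m_0$ so that the $O(1)$ term in Proposition 6.1 is less than $b_Nm_0/4$. For small $g_*$, every block of $m_0$ steps then decreases $g^{-2}$ by at least $b_Nm_0/2$, while a single step changes it by at most $C_N$. This gives (5.1) with $C_2=m_0(C_N+b_N)$.

Together with Lemma 5.3, this shows that $(\mathrm I_j)$ and $g_j<g_*$ imply $(\mathrm I_{j+1})$. By (5.1) the coupling reaches $g_*$. The asymptotics follow by applying Proposition 6.1 with $m$ arbitrarily large. ∎

## 7 Proof of the main theorem

Let $g_{\rm b}\to0$ and take $n$ from Corollary 6.2, so that $n\to\infty$. Set $\varepsilon=L^{-n}$ and $\nu_\varepsilon=\prod_{i<n}\theta_i$. Then the macroscopic coordinates are those of level $n$, and the corollary gives the stated behaviour of $g_\varepsilon$ and $\nu_\varepsilon$.

*Absence of large fields.* Keep the constants $\ell_i$, and evaluate the same maps $\xi\mapsto\phi_i$ on the periodic noise. On a macroscopic ball of radius $5$, this noise can be coupled to agree with the noise on the whole space. By Lemma 3.3 and (4.1), the truncation at level $i$ acts somewhere in a given unit ball with probability at most $e^{-c/g_i^2}$.

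Let $\Omega_\varepsilon$ be the event that no truncation acts at any level in $[-3,3]\times\mathbf T^4$. At level $n-k$ this region is covered by $C(2L^6)^k$ unit balls. By (5.1),
$$\mathbf P(\Omega_\varepsilon^c)\le C_N\sum_{k\ge0}(2L^6)^k\exp\Big(-\frac c{4g_*^2}-\frac{c\,b_Nk}2\Big).$$
Since $c$ is absolute and $b_N$ is proportional to $N$, the series converges for $N\ge N_0$. For small $g_*$ the right side is at most $e^{-c'/g_*^2}$. This and Lemma 5.1 are the only places where $N$ must be large.

*Construction of the solution.* Let $\vartheta(t)$ be smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Let $A^{(0)}$ be the small solution of
$$A_0=\partial_jA_j,\qquad A=\vartheta\,G_0\big(\vartheta\,(f_n[A]+J_0(A))\big).$$
It exists because $f_n$ has size at most $C\delta$. By (2.1), it satisfies $\mathcal E(A)=f_n[A]$ for $|t|\le2$.

Given $A^{(k)}$, let $A^{(k+1)}=A^{(k)}+a$, where $a$ solves (3.3) for the step from level $n-k-1$ to level $n-k$. These connections are periodic and adapted. In the coordinates of its own level, each has norm less than one. This proves (2).

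On $\Omega_\varepsilon$, identity (3.4) gives inductively $\mathcal E(A^{(k)})=f_{n-k}[A^{(k)}]$ in those coordinates, for macroscopic times $|t|\le2$. For $k=n$ this is (2.2). Substituting these equations in (3.3) gives (2.4) for $t\in[0,1]$. This proves (1).

*The curvature.* Work at level $n-k$ and put $g=g_{n-k}$. Here constants may depend on $g_*$. By Lemma 3.3, the periodic noise can be replaced locally by the non-periodic one, with an error $Ce^{-cL^k}$.

By Lemma 3.2, the local norm of $A^{(k)}$ is at most $C/L$ times that of $A^{(k-1)}$, plus a random variable with all moments $O(g)$. Hence all its moments are $O(g)$.

Fix $m$, and let $k$ be large and $n-k\ge m$. Expanding the $m$ steps on either side of level $n-k$ to first order gives, in local $L^4$ norms,
$$A^{(k)}_j=M_m*\big(\mathcal S^m\zeta_{n-k-m}\big)_j+O(L^{-m}g)+O_m(g^2),$$
where
$$\hat M_m(q)=\frac{1-\hat P_m(q)}{iq_0+|\vec q|^2}\prod_{0\le i<m}\hat\kappa_0(L^{-i}q)^2 .$$
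The spectral density of $\mathcal S^m\zeta_{n-k-m}$ is $2g^2(1+O(L^{-m}|q|)+O_m(g^2))$. Moreover $F_{ij}=\partial_iA_j-\partial_jA_i+O(g^2)$.

The square of the leading term is stationary, with exponentially decaying covariance. Its average over the growing region $[0,1]\times\mathbf T^4$ therefore concentrates around its mean. Letting $n\to\infty$, then $k\to\infty$, then $m\to\infty$, we obtain
$$g^{-2}L^{-4k}\mathcal F_k\to c_0(N^2-1)\quad\text{in }L^1,$$
with
$$c_0=12\int\frac{|\vec q|^2}{q_0^2+|\vec q|^4}\prod_{i\ge0}|\hat\kappa_0(L^{-i}q)|^4\,\frac{dq}{(2\pi)^5}\in(0,\infty).\tag{7.1}$$

For fixed $k$, the quantity $\mathcal F_k$ is a bounded continuous function of $A^{(k)}$, so this passes to any limit point. Since $g_{n-k}^{-2}=(b_N+o(1))k$, we obtain (2.5). ∎

## Appendix A An averaging lemma

**Lemma A.1.** *Let $U$ be a scalar random field such that $\|\Delta_RU(x)\|_s\le e^{-R}(a\sqrt s+bs)$ for all $x$, $R$ and even $s\le p$. Let $|\Psi|\le r^{-3}$ be supported in a ball of radius $Cr$, with $r\ge1$. Then*
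$$\Big\|\int\Psi\,(U-\mathbf EU)\Big\|_p\le C\big((a+b)\sqrt p+b\,r^{-3}p\big).$$

*Proof.* Let $Z_1,\dots,Z_M$ be independent and centred, with $\|Z_i\|_s\le a\sqrt s+bs$ for $s\le p$. After symmetrisation, the $p$-th moment of their sum is an increasing function of their even moments up to order $p$. These moments are dominated by those of $C(a\mathcal N+b\mathcal X)$, with $\mathcal N$ Gaussian and $\mathcal X$ an independent two-sided exponential. Bernstein's inequality gives
$$\Big\|\sum_iZ_i\Big\|_p\le C\big((a+b)\sqrt{Mp}+bp\big).$$

Write $U(x)-\mathbf EU(x)$ as the telescoping sum of its conditional expectations given the noise in $B(x,R)$, for $R=1,2,4,\dots$. The $R$-th difference is centred, depends only on that ball, and has moments at most $Ce^{-R/2}(a\sqrt s+bs)$.

Cut space-time into boxes of radius $R$. They fall into $C$ classes, within each of which the box integrals are independent. Apply the bound above with $M\le C(1+r/R)^6$ and the prefactor $r^{-3}R^6e^{-R/2}$. Summing over $R$ concludes the proof. ∎

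## Appendix B Symbolic index

| Symbol | Meaning | Section |
|---|---|---|
| $\mathcal E,\ \mathcal L_A,\ J_A$ | Yang–Mills operator, its linearisation, and the remainder | 2.1 |
| $\Gamma_A,\ \kappa_A$ | Truncated Green's function and covariant mollifier | 2.1 |
| $\ell=\alpha Y+\beta F_{0\cdot}$ | Marginal terms | 2.2 |
| $\mathcal S,\ \mathcal T,\ \operatorname{Loc}$ | Rescaling, linearised step, local part | 3.1 |
| $\phi_n,\ \hat\phi_n,\ f_n,\ \zeta_n$ | State, its truncation, effective force, effective noise | 3.3 |
| $g_n,\ \theta_n$ | Running coupling and change of time unit | 3.3 |
| $\Delta_R$ | Effect of resampling the noise beyond distance $R$ | 4 |
| $w_n,\ \mathfrak c_q(n)$ | Gauge defect and size of cumulants | 5 |
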